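# Single hypergraphs with any prescribed stability number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Mubayi constructed a finite family of triple systems with stability number two. We show that for every $r\ge3$ and every $t\in\{1,2,\dots,\infty\}$ there is a *single* $r$-graph with stability number $t$, and we determine its Turán number for all large $n$. This follows from a transfer theorem: every finite family of $r$-graphs can be replaced by one $r$-graph whose near-extremal hypergraphs are those of the family, joined with a fixed number of independent sets.

## 1. Introduction

An $r$-graph is an $r$-uniform hypergraph. Throughout, $r\ge3$, $s=r-1$, and $\mathcal F$ is a finite nonempty family of $r$-graphs, each having an edge. Its Turán number is $\mathrm{ex}(n,\mathcal F)$ and its Turán density is $\pi(\mathcal F)$.

A sequence of $\mathcal F$-free $r$-graphs is *near-extremal* if the orders tend to infinity and the edge densities tend to $\pi(\mathcal F)$. Let $\mathrm{dist}$ denote edit distance up to isomorphism. The *stability number* $\xi(\mathcal F)$ is the least $t$ for which there are $n$-vertex $r$-graphs $G_1(n),\dots,G_t(n)$ such that $\min_i\mathrm{dist}(H,G_i(n))=o(n^r)$ along every near-extremal sequence, where $n=v(H)$. If there is no such $t$, then $\xi(\mathcal F)=\infty$.

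### Previous results

Liu and Mubayi [10] found a finite family of 3-graphs with $\xi=2$ and determined its Turán number when $6\mid n$. Liu, Mubayi and Reiher [11] obtained every finite value of $\xi$, and Hou, Li, Liu, Mubayi and Zhang [7] obtained $\xi=\infty$. Liu and Pikhurko [12] found still richer sets of extremal constructions. All these results forbid families.

Less is known for one forbidden hypergraph.

- Balogh, Clemen and Luo [3] found single 3-graphs with exponentially many extremal constructions, but with $\xi=1$.
- Li and Liu [8] found a single 3-graph with $\pi=2/9$ and $\xi=\infty$. They do not determine its exact Turán number or classify its near-extremal 3-graphs.
- Xiao and Yang [15, Theorem 3.5], building on [1], convert certain finite-family problems with constructions of bounded weak chromatic number into problems with one forbidden hypergraph. Their conclusion is the value of the Turán density.

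To our knowledge, no single hypergraph with $1<\xi<\infty$ was known, and the exact Turán number was not known for any single hypergraph with $\xi>1$.

### New results

The *join* $J(G;n_1,\dots,n_q)$ consists of $G$, of $q$ further disjoint independent sets of sizes $n_1,\dots,n_q$, and of all $r$-sets not contained in one of these $q+1$ parts. We write $J_n(G)$ when the total order is $n$ and $n_1,\dots,n_q$ are as equal as possible.

For finite $t$, fix $m>2(r+t)$ with $\binom mr>r2^rm^2$. For $1\le i\le t$, let $T_i$ be the complete $r$-graph on $m$ vertices minus two vertex-disjoint tight cycles of lengths $r+i$ and $m-r-i$. Let $g(n)$ be the largest number of edges in an $n$-vertex blowup of some $T_i$. For $t=\infty$, let $g(n)=\prod_{i=0}^{s}\lfloor (n+i)/r\rfloor$.

**Theorem 1.** *Let $r\ge3$ and $t\in\{1,2,\dots,\infty\}$. For every sufficiently large $q$ there is a single $r$-graph $F$ such that $\xi(F)=t$ and, for all large $n$,*
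$$\mathrm{ex}(n,F)=\binom nr-\min_{n_0+\dots+n_q=n}\Big(\sum_{a=0}^q\binom{n_a}r-g(n_0)\Big).\tag{1}$$
*If $t$ is finite, then the following also hold.*

1. *There is $\zeta>0$ such that, for large $n$, every $n$-vertex $F$-free $r$-graph of minimum degree at least $(\pi(F)-\zeta)n^s/s!$ is contained in some $J(G;n_1,\dots,n_q)$, where $G$ is a blowup of some $T_i$. Near-extremal $F$-free $r$-graphs take this form after the deletion of $o(n)$ vertices.*
2. *For infinitely many $n$ there are exactly $t$ extremal $r$-graphs, and their pairwise distances are $\Omega(n^r)$.*

The transfer theorem needs a few definitions. An $r$-graph is *$\mathcal F$-hom-free* if no member of $\mathcal F$ has a homomorphism to it, or equivalently, if all its blowups are $\mathcal F$-free. Let $\mathrm{ex}^*(n,\mathcal F)$ be the maximum size of such an $r$-graph on $n$ vertices.

A *$(q,\mathcal F)$-colouring* of $H$ is an ordered partition $V_0,\dots,V_q$ of $V(H)$, with empty parts allowed, such that $H[V_0]$ is $\mathcal F$-hom-free and $V_1,\dots,V_q$ are independent.

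The *extremal space* $\mathcal E(\mathcal F)$ is the set of limits of homomorphism-density vectors of near-extremal sequences. It is compact in the product topology.

**Theorem 2.** *Suppose that the members of $\mathcal F$ have at most $k$ vertices, and let $q\ge q_0(r,k)$, where $q_0$ is given in Section 3. Put*
$$c=(1-\pi(\mathcal F))^{-1/s},\qquad \rho=1-(c+q)^{-s},\qquad \alpha=\frac c{c+q}.$$
*There are a single $r$-graph $F$, computable from $\mathcal F$ and $q$, and $\zeta>0$ with the following properties.*

*(a) Every $(q,\mathcal F)$-colourable $r$-graph is $F$-hom-free. Conversely, every $n$-vertex $F$-hom-free $r$-graph of minimum degree at least $(\rho-\zeta)n^s/s!$ is $(q,\mathcal F)$-colourable.*

*(b) We have $\pi(F)=\rho$. Up to $o(n^r)$ edits, the near-extremal $F$-free sequences are exactly the sequences $J_n(G)$, where $G$ is near-extremal for $\mathcal F$ and has $\lfloor\alpha n\rfloor$ vertices.*

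*(c) We have $\xi(F)=\xi(\mathcal F)$, and $\mathcal E(F)$ is homeomorphic to $\mathcal E(\mathcal F)$.*

*(d) Suppose that $\pi(\mathcal F)>0$ and that some member of $\mathcal F$ can be partitioned into two independent sets. Then, for large $n$, the converse in (a) holds for $F$-free $r$-graphs, and (1) holds with $\mathrm{ex}^*(n_0,\mathcal F)$ in place of $g(n_0)$. The extremal $r$-graphs are exactly the $(q,\mathcal F)$-colourable ones of maximum size.*

Parts (a)–(c) apply to every finite family. The hypothesis of (d) holds, for example, whenever $0<\pi(\mathcal F)<1-2^{-s}$. The $r$-graph $F$ is very large, and we make no attempt to minimise it.

**Method and credit.** Categorical products were used as forbidden hypergraphs in [8, 9, 15]. The join, the formula for $\rho$, and the plan of recovering a colouring of one factor from rows that use few colours appear in [15], as does a bounded-witness argument related to Lemma 8. The greedy choice in Lemma 3(i) is the idea behind the tree suspensions of [1].

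We add an elementary product theorem that needs no bound on the chromatic number (Proposition 5). It is in the spirit of Greenwell and Lovász [6], and its proof borrows decisive sets from the proof of Arrow's theorem [2]. We also add a rigidity lemma that preserves the extremal structure (Lemma 9), and a marked product that gives exact results (Proposition 6).

## 2. Preliminaries

Fix $\mathcal F$, $k$ and $c$ as in Theorem 2, and put $C=2^k$. Since $\pi(\mathcal F)\le1-1/\binom kr$, we have $1\le c\le C$.

In Sections 2–5, *colouring* means $(q,\mathcal F)$-colouring. Colourings pull back along homomorphisms. A partition is a colouring if and only if its restriction to every set of at most $k$ vertices is one. The class $V_0$ of a colouring contains no complete $r$-graph $K_k$.

We use four standard facts.

**(F1)** (Erdős [4].) Fix $N$, $p$ and $\gamma>0$. If $|V|$ is large, every subset of $V^N$ of density at least $\gamma$ contains a product $Z_1\times\dots\times Z_N$ with all $|Z_i|=p$.

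**(F2)** An $n$-vertex $\mathcal F$-free $r$-graph can be made $\mathcal F$-hom-free by deleting $o(n^r)$ edges. Indeed, by (F1) it has $o(n^{v(X)})$ copies of each homomorphic image $X$ of a member of $\mathcal F$, so the hypergraph removal lemma [5, 14] applies. In particular, if $\pi(\mathcal F)>0$, then a single edge is $\mathcal F$-hom-free and so $\pi(\mathcal F)\ge r!/r^r$.

**(F3)** Give the vertices of an $\mathcal F$-hom-free $r$-graph nonnegative weights of total $w$, and give tuples the product weight. Then the ordered $r$-tuples that do not form edges have total weight at least $w^r/c^s$. Tuples with repetitions count as non-edges. This holds because all blowups are $\mathcal F$-free.

**(F4)** (Pruning.) Let $0<\zeta<\rho$. From an $n$-vertex $H$, repeatedly delete a vertex of degree less than $(\rho-\zeta)p^s/s!$, where $p$ is the current order. If the final $r$-graph has order $n'\ge0$ and at most $\rho (n')^r/r!+O(1)$ edges, then
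$$r!\,e(H)\le \rho n^r-\zeta\big(n^r-(n')^r\big)+O(n^s).$$

For a vertex $v$ of an $n$-vertex $r$-graph $H$, let
$$M(v)=\{(x_1,\dots,x_s)\in V(H)^s:\{v,x_1,\dots,x_s\}\text{ is not an edge}\}.$$
Call $H$ *$Q$-dense* if its minimum degree is at least $(1-Q^{-s})n^s/s!$. We then give every vertex weight $Q/n$, and write $\mu$ for this weight and its products. Thus
$$\mu(V(H))=Q,\qquad \mu(M(v))\le1\quad\text{for every }v.$$
An independent set $U$ has weight at most 1, since $U^s\subseteq M(v)$ for $v\in U$.

## 3. Colourings of products

Put
$$\eta=\tfrac1{30},\quad\theta=(1-\eta^s)^{1/s},\quad\beta=\eta(1-\theta),\quad b=\lceil1+2^s+2C+8/\beta\rceil,\quad q_0=2^{bk}.$$
Let $q\ge q_0$, so that $q\ge42$ and $\beta q\ge2C$. In this section, $q$-dense $r$-graphs carry weights of total $q$.

A set $M\subseteq V^d$ is *$(u_1,\dots,u_d)$-avoidable* if there is a rule of the following kind. Given $x_1,\dots,x_{i-1}$, the rule forbids a set of weight at most $u_i$ for $x_i$, and every sequence $(x_1,\dots,x_d)$ obeying the rule lies outside $M$. A vertex $v$ is *loose* if $M(v)$ is $(\theta,\dots,\theta)$-avoidable.

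**Lemma 3.** *Let $H$ be $q$-dense, with vertex set $V$.*

*(i) If $M\subseteq V^d$ and $\mu(M)\le u_1\cdots u_d$, where all $u_i>0$, then $M$ is $(u_1,\dots,u_d)$-avoidable. In particular, every $M(v)$ is $(1,\dots,1)$-avoidable.*

*(ii) If $v$ is not loose, then for each $i\le s$ the set $M(v)$ is avoidable with $u_i=1+2\eta$ and all other entries equal to $\eta$.*

*(iii) If $\ell\ge r$ and $U_1,\dots,U_\ell\subseteq V$ have weight at least $2^\ell$, then some vertices $x_i\in U_i$ form a $K_\ell$.*

*Proof.* Write $M_x$ for the set of tuples $y$ with $(x,y)\in M$.

(i) For $d=1$, forbid $M$. For $d>1$, first forbid $\{x:\mu(M_x)>u_2\cdots u_d\}$, which has weight at most $u_1$. Then apply induction to $M_{x_1}$.

(ii) Let $M=M(v)$ and $B=\{x:\mu(M_x)>\theta^{s-1}\}$. If $\mu(B)\le\theta$, then forbidding $B$ and applying (i) shows that $v$ is loose. So $\mu(B)>\theta$, and the tuples of $M$ that start in $B$ have weight at least $\theta^s=1-\eta^s$.

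By symmetry of $M$, its tuples with $i$-th entry outside $B$ have weight at most $\eta^s$. They are therefore $(\eta,\dots,\eta)$-avoidable. In addition, forbid $B$ at step $i$. This proves (ii), since $\mu(B)\le\theta^{1-s}\le(1-\eta^s)^{-1}\le1+\eta$.

(iii) Fix a $(1,\dots,1)$-rule for each $M(v)$, and choose $x_1,\dots,x_\ell$ in order. When choosing $x_i$, consider every sequence $i_0<\dots<i_d<i$ with $0\le d<s$, and obey the rule for $M(x_{i_0})$ with history $x_{i_1},\dots,x_{i_d}$. The total forbidden weight is less than $2^\ell$. Every $r$ of the chosen vertices form an edge. ∎

The *product* $P=\prod_{j\in\Lambda}H_j$ has vertex set $\prod_jV(H_j)$. An $r$-set is an edge of $P$ if its projection to every factor is an edge.

Suppose that the factors are $q$-dense. A *cover* of $A\subseteq V(P)$ of *cost* $(u_j)_j$ consists of sets $D_j\subseteq V(H_j)$ with $\mu(D_j)\le u_j$, such that every $x\in A$ has $x_j\in D_j$ for some $j$. A box $\prod_j U_j$ is *large* if all $\mu(U_j)\ge C$. By Lemma 3(iii), applied in each coordinate, any $k$ large boxes contain a $K_k$ with one vertex chosen from each box.

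**Lemma 4.** *Let $v\in V(P)$ and $X_1,\dots,X_s\subseteq V(P)$. Suppose that there is no edge $\{v,x^1,\dots,x^s\}$ with $x^i\in X_i$ for all $i$. If each $M(v_j)$ is $(u_{1j},\dots,u_{sj})$-avoidable, then some $X_i$ has a cover of cost $(u_{ij})_j$.*

*Proof.* Otherwise we can choose $x^1\in X_1,\dots,x^s\in X_s$ in turn, obeying the rules in all coordinates at once. Together with $v$ they form an edge. ∎

**Proposition 5.** *Let $P$ be a finite product of at least two $q$-dense $r$-graphs. Partition $V(P)$ into a $K_k$-free set $A_0$ and independent sets $A_1,\dots,A_q$. Then there is a coordinate $j$ such that every row $\{x\in V(P):x_j=y\}$, $y\in V(H_j)$, meets at most $b$ of the parts.*

*Proof.* We call the elements of $[q]=\{1,\dots,q\}$ colours.

*Step 1: costs.* For each colour $a$, choose $v^a\in A_a$, or any vertex $v^a$ if $A_a$ is empty. Call a coordinate $j$ *tight* if $v^a_j$ is loose for fewer than $\eta q$ colours $a$. Define high and low costs by
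$$(h^a_j,l^a_j)=\begin{cases}(\theta,\theta)&\text{if $v^a_j$ is loose},\\ (1+2\eta,\eta)&\text{if $v^a_j$ is not loose and $j$ is tight},\\ (1,1)&\text{otherwise.}\end{cases}$$
By Lemma 3, $M(v_j^a)$ is avoidable with $h_j^a$ in any one prescribed position and $l_j^a$ in all the others.

For every coordinate $j$ and every $R\subseteq[q]$ with $|R|\ge q/7$,
$$\sum_{a\in R}l^a_j+\sum_{a\notin R}h^a_j\le(1-\beta)q.\tag{2}$$
Indeed, if $j$ is not tight, then all terms are at most 1 and at least $\eta q$ of them equal $\theta$. If $j$ is tight, then all terms are at most $1+2\eta$ and at least $(1/7-\eta)q$ of them equal $\eta$. The sum is then at most $(1+3\eta-1/7)q\le(1-\eta)q$.

*Step 2: a decisive coordinate.* Say that $I\subseteq\Lambda$ *handles* a colour $a$ if $A_a$ has a cover of cost $h^a_j$ for $j\in I$ and $l^a_j$ for $j\notin I$. This property passes to supersets of $I$.

For every $I$ and $a$, either $I$ or $\Lambda\setminus I$ handles $a$. To see this, apply Lemma 4 to $v^a$ with all $X_i=A_a$. Put the high cost in position 1 for $j\in I$, and in position 2 for $j\notin I$. (This uses $r\ge3$.) The lemma shows that one of $I$, $\Lambda\setminus I$ and $\emptyset$ handles $a$. In particular, $\Lambda$ handles every colour.

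Call $I$ *decisive* if it handles at least $q/2$ colours. For each $I$, either $I$ or its complement is decisive.

We claim that any three decisive sets $I_1,I_2,I_3$ have a common element. Choose disjoint sets $R_1,R_2,R_3$ of $\lfloor q/6\rfloor\ge q/7$ colours such that $I_i$ handles all of $R_i$. Use the corresponding covers for these colours, and covers given by $\Lambda$ for the other colours. If $I_1\cap I_2\cap I_3=\emptyset$, then (2) bounds the total cost in every coordinate by $(1-\beta)q\le q-C$. The uncovered box is large and lies in $A_0$. So $A_0$ contains a $K_k$, a contradiction.

Take an inclusion-minimal decisive set $I$. It is nonempty by the claim; let $j\in I$. By minimality $I\setminus\{j\}$ is not decisive, so $(\Lambda\setminus I)\cup\{j\}$ is. This set, $I$ and $\Lambda\setminus\{j\}$ have no common element. Hence $\Lambda\setminus\{j\}$ is not decisive, and $\{j\}$ is decisive.

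For each colour $a$, choose a cover $(D^a_i)_{i\in\Lambda}$ of $A_a$, given by $\{j\}$ when possible and by $\Lambda$ otherwise. By (2),
$$\sum_a\mu(D^a_i)\le(1-\beta)q\quad(i\ne j),\qquad\text{while}\qquad \sum_a\mu(D^a_j)\le2q.\tag{3}$$

*Step 3: robust rows.* Let $P'=\prod_{i\ne j}H_i$. For $y\in V(H_j)$, put $A_a(y)=\{z\in V(P'):(y,z)\in A_a\}$. For a colour $a$, call $y$ *$a$-robust* if $A_a(y)$ has no cover of cost $(1,\dots,1)$ in $P'$. Then
$$A_a(y)\neq\emptyset\ \text{ and }\ y_1,\dots,y_s\text{ are $a$-robust}\quad\Longrightarrow\quad(y_1,\dots,y_s)\in M(y).\tag{4}$$
Indeed, Lemma 4 gives an edge of $P'$ with one vertex chosen from each of $A_a(y),A_a(y_1),\dots,A_a(y_s)$. If $\{y,y_1,\dots,y_s\}$ were an edge of $H_j$, then $A_a$ would contain an edge. In particular, the $a$-robust vertices form an independent set, of weight at most 1.

Let $Y$ be the set of vertices lying in more than $\beta q/2$ of the sets $D^a_j$. By (3), $\mu(Y)\le4/\beta$. Let $U$ be the set of vertices outside $Y$ that are robust for no colour.

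Fix $y\in U$. If $y\notin D^a_j$, then $(D^a_i)_{i\ne j}$ covers $A_a(y)$. For the at most $\beta q/2$ other colours, use covers of cost $(1,\dots,1)$. By (3), weight at least $\beta q/2\ge C$ remains in every coordinate. So $A_0(y)$ contains a large box.

If $\mu(U)\ge C$, choose a clique $y_1,\dots,y_k$ in $U$, and then a clique $z_1,\dots,z_k$ in $P'$ with $z_\nu\in A_0(y_\nu)$. This gives a $K_k$ in $A_0$. Therefore $\mu(U)<C$.

We can thus choose disjoint sets $E_1,\dots,E_q$ of total weight at least $q-C-4/\beta$, where $E_a$ consists of $a$-robust vertices. Each has weight at most 1, so at most $2C+8/\beta$ of them have weight below $1/2$.

Finally, let $y$ be any vertex of $H_j$. If $A_a(y)\ne\emptyset$, then $E_a^s\subseteq M(y)$ by (4). As $\mu(M(y))\le1$, this happens for at most $2^s$ colours with $\mu(E_a)\ge1/2$. Counting $A_0$ as well, the row of $y$ meets at most $b$ parts. ∎

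A *marked obstruction* is a pair $(H,W)$ such that $H$ is not colourable, $W\subseteq V(H)$, $|W|\le k$, and $H-W$ is $q$-dense.

**Proposition 6.** *Given a finite nonempty list of marked obstructions $(H_j,W_j)$, one can construct a non-colourable $r$-graph $F$ with homomorphisms $F\to H_j$ under which every vertex of $W_j$ has exactly one preimage.*

*Proof.* Repeating an entry if necessary, assume that the list has at least two entries. By Lemma 3(iii) and $q\ge2^{bk}$, each $H_j-W_j$ contains a clique $z_j^1,\dots,z_j^{bk}$. For $y\in V(H_j)$ and $\nu\le bk$, let $\langle j,y,\nu\rangle$ be the vertex of $\prod_iH_i$ whose $j$-th coordinate is $y$ and whose $i$-th coordinate is $z_i^\nu$ for all $i\ne j$.

Enumerate each $W_j$ as $w_j^1,w_j^2,\dots$, and let $P=\prod_j(H_j-W_j)$. Let $F$ be the subgraph of $\prod_jH_j$ induced by $V(P)$ together with all the vertices $\langle j,w_j^\nu,\nu\rangle$. The projections are homomorphisms with the required property.

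Suppose that $\phi$ is a colouring of $F$. Apply Proposition 5 to its restriction to $P$, obtaining a coordinate $j$. Define $\psi$ on $V(H_j)$ as follows.

- For $y\notin W_j$, let $\psi(y)$ be a value that $\phi(\langle j,y,\nu\rangle)$ takes for at least $k$ indices $\nu$. It exists because the row of $y$ has at most $b$ values.
- For $y=w_j^\nu$, let $\psi(y)=\phi(\langle j,y,\nu\rangle)$.

Let $X\subseteq V(H_j)$ have at most $k$ vertices. Choose distinct indices $\nu(y)$, $y\in X$, such that $\langle j,y,\nu(y)\rangle$ is a vertex of $F$ with value $\psi(y)$. This is possible: give the marked vertices their own indices, then treat the others greedily. The map $y\mapsto\langle j,y,\nu(y)\rangle$ is a homomorphism $H_j[X]\to F$, so $\psi$ restricts to a colouring of $H_j[X]$. Hence $\psi$ is a colouring of $H_j$, a contradiction. ∎

## 4. Obstructions of bounded size

In the next two lemmas, $Q>Q'\ge1$ and $0<\gamma\le (Q')^{-s}-Q^{-s}$. Put $\kappa=\gamma^2/(2s^2)$.

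**Lemma 7.** *Let $H$ be $Q$-dense on $n$ vertices, let $X\subseteq V(H)$, let $N\ge(|X|+1)/\kappa$, and put $p=N+|X|$. Choose vertices $z_1,\dots,z_N$ independently and uniformly. With probability at least $1-pe^{-\kappa N}-p^2/n$, they are distinct, lie outside $X$, and together with $X$ induce a $Q'$-dense $r$-graph.*

*Proof.* A coincidence has probability at most $p^2/n$.

Fix $v\in X$, or condition on $v=z_i$. Count the $s$-tuples of distinct indices, other than $i$, whose vertices form a tuple in $M(v)$. The expected count is at most $Q^{-s}N^s$, and changing one sampled vertex changes the count by at most $sN^{s-1}$. By the bounded differences inequality [13], the count exceeds $(Q^{-s}+\gamma/2)N^s$ with probability at most $e^{-\kappa N}$.

The tuples not counted have a repeated entry or an entry in $X\cup\{v\}$. There are at most $s^2(|X|+1)p^{s-1}\le\gamma p^s/2$ of them. A union bound over $v$ finishes the proof. ∎

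A *local rule* declares certain maps from $V(H)$ to a fixed finite palette *admissible*, in such a way that a map is admissible if and only if its restrictions to all induced subgraphs on at most $k$ vertices are. Colourings are one example. Homomorphisms to a fixed $r$-graph are another, with $k=r$.

**Lemma 8.** *Fix a local rule. Suppose that no $Q'$-dense $r$-graph has two admissible maps differing at exactly one vertex. Then every $Q$-dense $r$-graph with no admissible map has an induced subgraph on at most $L$ vertices with no admissible map. Here $L$ is computable from $r$, $k$, $\gamma$ and the size of the palette.*

*Proof.* Choose $N$ large in terms of $\kappa$. We may assume that the order of $H$ is large in terms of $N$, since otherwise $H$ itself will do.

Sample $z_1,\dots,z_{2N}$ independently and uniformly. Call a sequence *dense* if its entries are distinct and induce a $Q'$-dense $r$-graph. By Lemma 7, with probability greater than $1/2$, all the windows
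$$(z_i,\dots,z_{i+N}),\qquad 1\le i\le N,$$
are dense. Fix $z_1,\dots,z_N$ so that the conditional probability is still greater than $1/2$, and put $S=\{z_1,\dots,z_N\}$.

For each $x\in V(H)$, the sequence $(z_{N+1},\dots,z_{2N},x)$ is also dense with probability greater than $1/2$, and this event is independent of $z_1,\dots,z_N$. So some choice of $z_{N+1},\dots,z_{2N}$, depending on $x$, makes all these sequences dense. Let $S_x=\{z_1,\dots,z_{2N},x\}$ for this choice. By hypothesis, two admissible maps on $H[S_x]$ that agree on $S$ agree successively at $z_{N+1},\dots,z_{2N}$ and $x$.

We claim that for each map $f$ from $S$ to the palette, there is a set $X_f\supseteq S$ of at most $k(2N+1)$ vertices to which $f$ has no admissible extension. If $f$ does not extend to some $S_x$, take $X_f=S_x$. Otherwise let $\psi(x)$ be the value at $x$ shared by all admissible extensions of $f$ to $S_x$. The map $\psi$ is not admissible, so it fails on some set $Y$ with $|Y|\le k$. Then $X_f=\bigcup_{y\in Y}S_y$ works.

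The union of all the sets $X_f$ has bounded size and carries no admissible map. ∎

**Lemma 9.** *There is a computable $\varepsilon=\varepsilon(r,k)\in(0,1)$ such that every $(c+q-\varepsilon)$-dense $r$-graph $H$ has the following properties.*

*(i) No two colourings of $H$ differ at exactly one vertex.*

*(ii) Under the hypothesis of Theorem 2(d), any two colourings of $H$ differ by a permutation of the indices $1,\dots,q$.*

*Proof.* Use weights of total $Q=c+q-\varepsilon$, and let $V_0,\dots,V_q$ be a colouring. The non-edge tuples in $V_0^r$ have weight at most $\mu(V_0)$, because $\mu(M(v))\le1$ for all $v$. So (F3) gives $\mu(V_0)\le c$. The other classes have weight at most 1. Hence
$$c-\varepsilon\le\mu(V_0)\le c,\qquad 1-\varepsilon\le\mu(V_a)\le1\quad(a\ge1).$$

We claim that, for small $\varepsilon$,
$$\mu(M(x)\cap V_a^s)>2/3\qquad\text{for all }0\le a\le q\text{ and }x\in V_a.\tag{5}$$
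For $a\ge1$ the left side is at least $(1-\varepsilon)^s$. Suppose that (5) fails for some $x\in V_0$, and increase the weight of $x$ by $6\varepsilon\le1$. Expanding in powers of the added weight, the non-edge tuples in $V_0^r$ now have weight at most
$$c+r\cdot6\varepsilon\cdot\tfrac23+(2C)^r(6\varepsilon)^2.$$
By (F3), they have weight at least $(c+5\varepsilon)^r/c^s\ge c+5r\varepsilon$. This is a contradiction when $36(2C)^r\varepsilon<r$, which proves (5).

Let $V'_0,\dots,V'_q$ be a second colouring. If $x\in V_a\cap V'_{a'}$, then (5) and $\mu(M(x))\le1$ give $\mu(V_a\cap V'_{a'})^s>1/3$. Since $s\ge2$,
$$V_a\cap V'_{a'}\ne\emptyset\quad\Longrightarrow\quad\mu(V_a\cap V'_{a'})>1/2.\tag{6}$$
A single vertex $x$ has weight at most $Q^{1-s}\le1/2$, because $\{x\}\times V(H)^{s-1}\subseteq M(x)$. So no set $V_a\cap V'_{a'}$ is a single vertex, which proves (i).

For (ii), let $A=V'_{a'}$ with $a'\ge1$. By (6) and $\mu(A)\le1$, the set $A$ lies inside one class $V_a$. If $a\ge1$, the same argument with the colourings exchanged gives $A=V_a$. It remains to exclude $A\subseteq V_0$.

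In that case put $B=V_0\setminus A$. By (F2), $c\ge(1-r!/r^r)^{-1/s}>1$. So for small $\varepsilon$, both $\mu(A)$ and $\mu(B)\ge c-1-\varepsilon$ are bounded below by a positive constant depending only on $r$. Each $x\in A$ satisfies
$$\mu(M(x)\setminus A^s)\le1-(1-\varepsilon)^s\le s\varepsilon.$$
Take a member of $\mathcal F$ that is partitioned into two independent sets. Map the vertices of one set to $A$ and those of the other to $B$, independently and uniformly. Each of its at most $C$ edges meets both sets, and so fails to map to an edge with probability $O_r(\varepsilon)$. For small $\varepsilon$ we obtain a homomorphism to $H[V_0]$, a contradiction. ∎

## 5. Proof of Theorem 2

### Construction of $F$

Take $\varepsilon$ from Lemma 9, and put
$$Q=c+q-\varepsilon/2,\qquad Q'=c+q-\varepsilon\ge q,\qquad \gamma=\varepsilon(q+C)^{-r}\le(Q')^{-s}-Q^{-s}.$$
Define $\zeta>0$ by $\rho-\zeta=1-Q^{-s}$. The degree condition in (a) then says that $H$ is $Q$-dense.

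By Lemmas 8 and 9(i), every non-colourable $Q$-dense $H$ has a set $X$ of at most $L$ vertices such that $H[X]$ is not colourable. Call a sequence $(z_1,\dots,z_N)$ *good* if its entries are distinct and outside $X$, and the set $S$ of its entries makes $H[S\cup W]$ a $Q'$-dense $r$-graph for every $W\subseteq X$. By Lemma 7 and a union bound, there are $N$ and $L'\ge N+L+k$ such that at least half of all sequences are good whenever $v(H)>L'$.

It follows that every non-colourable $Q$-dense $H$ contains a non-colourable $q$-dense subgraph on at most $L'$ vertices. This subgraph is either $H$ itself or $H[S\cup X]$.

Let $F$ be given by Proposition 6 for the list of all marked obstructions on at most $L'$ vertices, up to isomorphism. The list is nonempty, by the previous paragraph applied to a large complete $r$-graph. The constants $L,N,L'$ are computable from $r,k,q$, so $F$ is computable.

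### Part (a)

Since $F$ is not colourable, it has no homomorphism to a colourable $r$-graph. Conversely, a non-colourable $Q$-dense $H$ contains a listed obstruction with empty marked set, so $F\to H$.

### Part (b)

Let $H$ be colourable, with classes of sizes $y_0n,\dots,y_qn$. Counting non-edge tuples inside the classes, (F3) and convexity give
$$1-\frac{r!\,e(H)}{n^r}\ \ge\ c\Big(\frac{y_0}c\Big)^r+\sum_{a=1}^qy_a^r\ \ge\ (c+q)^{-s}.\tag{7}$$
By strict convexity, asymptotic equality throughout holds exactly when:

- $y_0\to\alpha$, and $y_a\to1/(c+q)$ for $a\ge1$;
- $H[V_0]$ is near-extremal for $\mathcal F$;
- only $o(n^r)$ non-edges meet more than one class.

By (F2), there are $\mathcal F$-hom-free near-extremal $r$-graphs $G$ of every order. For $v(G)=\lfloor\alpha n\rfloor$, the join $J_n(G)$ is $F$-free by (a) and has density $\rho+o(1)$. Thus $\pi(F)\ge\rho$.

Now let $H$ be $F$-free with density at least $\rho-o(1)$. Make it $F$-hom-free by (F2), and prune it as in (F4). The result is colourable by (a). By (7) and (F4), $H$ has density $\rho+o(1)$ and only $o(n)$ vertices were deleted. So $\pi(F)=\rho$, and the equality conditions above apply. Deleting or cloning $o(n)$ vertices adjusts the class sizes to those of $J_n(G)$ with $v(G)=\lfloor\alpha n\rfloor$. Together with (F2) for $\mathcal F$, this proves (b).

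### Part (c)

We first prove a cancellation law. If $v(G)=v(G')=(\alpha+o(1))n$, then
$$\mathrm{dist}(J_n(G),J_n(G'))=o(n^r)\quad\Longleftrightarrow\quad\mathrm{dist}(G,G')=o(n^r).\tag{8}$$
Only the forward implication needs proof. The complement of a join is a disjoint union, so it suffices to cancel one clique at a time.

Suppose that $X\sqcup K$ and $X'\sqcup K'$ have the same vertex set and differ in $o(n^r)$ edges, where $K,K'$ are cliques of the same order $\Theta(n)$. An $r$-subset of $K$ meeting both $K\cap K'$ and $K\setminus K'$ is an edge of the first $r$-graph only. So the smaller of these two sets has size $o(n)$. After relabelling $o(n)$ vertices, either $K=K'$ or $K\cap K'=\emptyset$.

In the first case $X$ is $o(n^r)$-close to $X'$. In the second, let $R$ be the set of vertices outside $K\cup K'$. Then $X$ is close to $X'[R]\sqcup K'$, while $X'$ is close to $X[R]\sqcup K$, and $X[R]$ is close to $X'[R]$. This proves (8).

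If $G_1(\cdot),\dots,G_t(\cdot)$ witness $\xi(\mathcal F)\le t$, then by (b) the joins $J_n(G_i(\lfloor\alpha n\rfloor))$ witness $\xi(F)\le t$.

Conversely, suppose that $H_1(\cdot),\dots,H_t(\cdot)$ witness $\xi(F)\le t$. For each $p$, choose $n$ with $\lfloor\alpha n\rfloor=p$. Let $G_i(p)$ be a $p$-vertex $r$-graph whose join is closest to $H_i(n)$. For near-extremal $G$ of order $p$, the join $J_n(G)$ is $o(n^r)$-close to some $H_i(n)$, and hence to $J_n(G_i(p))$. By (8), $G$ is close to $G_i(p)$. Therefore $\xi(F)=\xi(\mathcal F)$.

Write $\tau(X,\cdot)$ for homomorphism density. For every connected $X$ with an edge,
$$\tau\big(X,\overline{J_n(G)}\big)=\alpha^{v(X)}\tau(X,\overline G)+q(c+q)^{-v(X)}+o(1).$$
In the limit, the densities of connected $r$-graphs in the complement and the full density vector determine each other continuously, by multiplicativity and inclusion–exclusion. So joining defines a continuous injection $\mathcal E(\mathcal F)\to\mathcal E(F)$. It is onto by (b), and is a homeomorphism by compactness.

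### Part (d)

Let $H$ be $Q$-dense and non-colourable, of large order $n$. We show that $H$ contains $F$. Take $X$ as in the construction.

There are only boundedly many possibilities for the labelled $r$-graph induced on $X\cup\{z_1,\dots,z_N\}$. So $\Omega(n^N)$ good sequences give the same one. By (F1), these sequences include a product $Z_1\times\dots\times Z_N$ with $|Z_i|=v(F)$. The sets $Z_i$ are disjoint from one another and from $X$. Fix a sequence $(z_1,\dots,z_N)$ in this product, with vertex set $S$.

We claim that $H[S\cup W]$ is non-colourable for some $W\subseteq X$ with $|W|\le k$. Suppose not, and fix a colouring $\phi$ of $H[S]$. By Lemma 9(ii) for $H[S]$, a colouring of $H[S\cup W]$ can be permuted to agree with $\phi$ on $S$. So $\phi$ extends to every such $S\cup W$. By Lemma 9(i) for $H[S\cup\{x\}]$, each $x\in X$ receives the same value $\psi(x)$ in all these extensions. Thus $\psi$ is a colouring on every set of at most $k$ vertices of $X$, and hence on $H[X]$. This contradiction proves the claim.

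The pair $(H[S\cup W],W)$ is therefore a listed marked obstruction. Take the homomorphism $F\to H[S\cup W]$ from Proposition 6. Send the unique preimage of each $w\in W$ to $w$, and send the preimages of each $z_i$ injectively into $Z_i$. This embeds $F$ in $H$, and proves the first assertion of (d).

Let $f(n)$ be the maximum size of a colourable $n$-vertex $r$-graph. It equals the right side of (1) with $\mathrm{ex}^*(n_0,\mathcal F)$ in place of $g(n_0)$, and $f(n)=(\rho+o(1))n^r/r!$. Cloning a vertex of maximum degree shows that
$$f(p)-f(p-1)\ge(\rho-\zeta)p^s/s!+1\qquad\text{for all }p\ge p_0.$$
Take $p_0$ large enough for the first assertion of (d) as well.

Let $n>p_0+\binom{p_0}r$, and let $H$ be $F$-free on $n$ vertices with $e(H)\ge f(n)$. Prune $H$ as in (F4). While the order exceeds $p_0$, each deletion increases the excess $e(H)-f(v(H))$ by at least 1. The order cannot reach $p_0$, since the excess would then exceed $\binom{p_0}r$. So the process stops at a colourable $r$-graph, whose excess is at most 0. Hence no vertex was deleted, $H$ is colourable, and $e(H)=f(n)$. ∎

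The last argument works with any smaller $\zeta>0$. So in case (d), extremal $F$-free $r$-graphs have minimum degree at least $(\rho-o(1))n^s/s!$.

## 6. Proof of Theorem 1

Let $\mathcal T$ be a finite nonempty set of $m$-vertex $r$-graphs, each with an edge, and let $k\ge r\binom{m+1}2$. Let $\mathcal F$ consist of all $r$-graphs on at most $k$ vertices that have no homomorphism to a member of $\mathcal T$. This family is closed under homomorphic images, so $\mathcal F$-free and $\mathcal F$-hom-free mean the same. Blowups of members of $\mathcal T$ are $\mathcal F$-free.

Enlarge each edge of the complete graph on $m+1$ vertices by $r-2$ new vertices. The result belongs to $\mathcal F$, and its old and new vertices form two independent sets. So Theorem 2(d) applies.

Call an $r$-graph *2-covered* if every pair of vertices lies in an edge. Zykov symmetrization shows that

> $(\ast)$ $\mathrm{ex}^*(n,\mathcal F)$ is attained by a blowup of a 2-covered subgraph of a member of $\mathcal T$.

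Indeed, among all extremal $r$-graphs choose one that is a blowup of an $r$-graph $T$ of minimum order. If two vertices of $T$ lie in no common edge, the edge count is affine in their two class sizes. One class can then be moved into the other without loss, contradicting minimality. So $T$ is 2-covered. If $v(T)>m$, then $m+1$ of its vertices, with edges covering their pairs, form a member of $\mathcal F$. Hence $v(T)\le m\le k$. So $T$ maps to a member of $\mathcal T$, necessarily injectively.

### Finite $t$

Take $\mathcal T=\{T_1,\dots,T_t\}$, with $k$ to be chosen below. By $(\ast)$, $\mathrm{ex}^*(n,\mathcal F)=g(n)$. The complements of the $T_i$ are pairwise non-isomorphic and $r$-regular, with $m$ edges each. Since $\binom{m-2}{r-2}>r$, each $T_i$ is 2-covered.

**Optimal blowups.** Put $\lambda=\big(\binom mr-m\big)/m^r$. Let $y$ be a probability vector on $V(T_i)$, and put $\sigma=\sum_v(y_v-1/m)^2$. Maclaurin's inequality, comparing the $r$-th and second elementary symmetric polynomials, gives
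$$m^r\sum_{|e|=r}\prod_{v\in e}y_v\le\binom mr\Big(1-\frac{m\sigma}{m-1}\Big)^{r/2}\le\binom mr(1-\sigma).$$
With $z_v=my_v-1\ge-1$, every $r$-set $e$ satisfies
$$\prod_{v\in e}(1+z_v)\ge1+\sum_{v\in e}z_v-2^r\sum_{v\in e}z_v^2.$$
If $|z_v|\le1$ for all $v\in e$, this follows by expanding the product; otherwise the right side is negative. Sum this inequality over the $m$ non-edges of $T_i$. The linear terms cancel by regularity, and subtracting gives
$$\sum_{e\in T_i}\prod_{v\in e}y_v\le\lambda-m^{-r}\Big(\binom mr-r2^rm^2\Big)\sigma.\tag{9}$$
So $g(n)\le\lambda n^r$, and only balanced blowups attain this bound. In particular, $\pi(\mathcal F)=r!\lambda$, and $c=(1-r!\lambda)^{-1/s}>1$ does not depend on $k$.

**Stability.** Let $G$ be $(c-\delta)$-dense on $n$ vertices, with a homomorphism to $T_i$. By (9), its class proportions are $1/m+o(1)$ as $\delta\to0$.

Suppose that a second homomorphism differs from the first only at $x$. The other $s$ vertices of any edge through $x$ then have distinct images, which avoid both images of $x$. So $x$ has degree at most $\big(\binom{m-2}s+o(1)\big)(n/m)^s$. But the minimum degree is at least
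$$(r\lambda-o(1))n^s=\Big(\binom{m-1}s-r-o(1)\Big)(n/m)^s.$$
For small $\delta$ this contradicts $\binom{m-2}{s-1}>r$.

Fix such a $\delta<c-1$. Apply Lemma 8 to homomorphisms to each $T_i$, with $Q=c-\delta/2$ and $Q'=c-\delta$. Let $L$ be the resulting bound, and choose $k\ge\max\{tL,\ r\binom{m+1}2\}$. If a $(c-\delta/2)$-dense $r$-graph maps to no $T_i$, the union of its $t$ bounded obstructions belongs to $\mathcal F$. Therefore

> $(\ast\ast)$ every $(c-\delta/2)$-dense $\mathcal F$-free $r$-graph has a homomorphism to some $T_i$.

By (F4), used with $r!\lambda$ in place of $\rho$, and by (9), every near-extremal $\mathcal F$-free $r$-graph is $o(n^r)$-close to a balanced blowup of some $T_i$.

These $t$ blowups are pairwise $\Omega(n^r)$ apart. Indeed, the blowup of $T_i$ contains $\Omega(n^m)$ copies of $T_i$. For $j\neq i$, the blowup of $T_j$ contains none, since a homomorphism $T_i\to T_j$ would be bijective and hence an isomorphism. One edit destroys $O(n^{m-r})$ copies. So $\xi(\mathcal F)=t$.

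Theorem 2 now gives a single $F$ with $\xi(F)=t$ that satisfies (1).

**Assertion 1.** Let $H$ be large, $F$-free and $(c+q-\delta')$-dense, where $\delta'\le\delta/2$ is small. By Theorem 2(d), it has a $(q,\mathcal F)$-colouring. The independent classes have weight at most 1, so $\mu(V_0)\ge c-\delta'$. Hence $H[V_0]$ is $(c-\delta')$-dense, and $(\ast\ast)$ applies to it. The statement about deleting $o(n)$ vertices follows from (F4).

**Assertion 2.** The polynomial $h(x)=\binom xr-\lambda x^r$ has degree $r$ and positive leading coefficient. Let $N$ be a large multiple of $m$. The tangent to $h$ at $N$ then lies strictly below $h$ on $[0,\infty)\setminus\{N\}$. Choose an integer $p$ with $\binom{p-1}s\le h'(N)\le\binom ps$, so that
$$\binom xr\ge\binom pr+h'(N)(x-p)\qquad\text{for all integers }x\ge0.$$
Put $n=N+qp$. Since $g(n_0)\le\lambda n_0^r$, these inequalities show that the quantity minimised in (1) is at least $h(N)+q\binom pr$. This value is attained. Equality forces $n_0=N$, and then $n_1=\dots=n_q=p$ by convexity.

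Extremal $r$-graphs satisfy the degree condition of Assertion 1, by the remark ending Section 5. So they are exactly the joins $J_n(G)$, where $G$ is the balanced $N$-vertex blowup of some $T_i$. Since $N\sim cp$, we have $N\sim\alpha n$. By (8), these $t$ joins are pairwise $\Omega(n^r)$ apart.

### Infinite $t$

We use the crossed blowup of [7], in the form given in [8], with $r-3$ extra vertices. Let $T$ have vertices $a_1,a_2$, the four points of $\{0,1\}^2$, and a set $R$ of $r-3$ further vertices. Its edges are the sets $\{a_i,u,u'\}\cup R$ with $u_i\ne u'_i$. Take $\mathcal T=\{T\}$, $m=r+3$ and $k=r\binom{m+1}2$.

A 2-covered subgraph of $T$ contains at most one $a_i$, and hence at most two points of $\{0,1\}^2$. So it has at most one edge. By $(\ast)$,
$$\mathrm{ex}^*(n,\mathcal F)=\prod_{i=0}^s\lfloor(n+i)/r\rfloor=g(n).$$

For $x\in[0,1/2]$, blow up $T$ with the following class sizes, up to rounding:

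- $n/(2r)$ for each of $a_1,a_2$;
- $xn/r$ for each of $00,11$, and $(1-x)n/r$ for each of $01,10$;
- $n/r$ for each vertex of $R$.

This blowup has $(1+o(1))(n/r)^r$ edges, so it is near-extremal. As in [8], we separate these blowups by their codegrees. Let $d(S)$ be the number of edges containing an $s$-set $S$.

For an edge $e$ and $v\in e$, we have $d(e\setminus\{v\})\sim n/r$, with one exception. If $v$ is a clone of some $a_i$ and the two points of $\{0,1\}^2$ used by $e$ are not antipodal, then $d(e\setminus\{v\})\sim n/(2r)$. The proportion of edges using antipodal points tends to $x^2+(1-x)^2$. Hence
$$\sum_Sd(S)^2=\sum_e\sum_{v\in e}d(e\setminus\{v\})=\big(r-x(1-x)+o(1)\big)(n/r)^{r+1}.$$
One edit changes this sum by $O(n)$. So distinct values of $x$ give near-extremal sequences at distance $\Omega(n^r)$, and $\xi(\mathcal F)=\infty$. Theorem 2 completes the proof. ∎

## 7. Further consequences

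**The Liu–Mubayi example.** The family $\mathcal M$ of [10] has $\pi(\mathcal M)=4/9$ and $\xi(\mathcal M)=2$, and $\mathrm{ex}^*(n,\mathcal M)=\mathrm{ex}(n,\mathcal M)$. For large $q$, Theorem 2 turns it into a single triple system with stability number 2 and Turán density $1-(q+3/\sqrt5)^{-2}$. The two near-extremal configurations are the joins of those in [10].

**Undecidability for one forbidden hypergraph.** For every sufficiently large fixed $r$, Li and Liu [9, Theorem 1.3] compute a finite family $\mathcal G$ of $r$-graphs from each input to a universal Turing machine. If the machine does not halt, then $\mathcal E(\mathcal G)$ is a point and $\xi(\mathcal G)=1$. If it halts, then $\mathcal E(\mathcal G)$ is disconnected.

In the halting case $\xi(\mathcal G)>1$. Indeed, by (F2) and blowing up, every extremal limit is realised along all orders $n$, and $o(n^r)$-close sequences have the same limit. Theorem 2(c) therefore gives the following.

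**Corollary 10.** *For every sufficiently large fixed $r$, no algorithm decides whether a single given $r$-graph $F$ satisfies $\xi(F)=1$. The same holds for deciding whether $\mathcal E(F)$ is a point, and whether it is connected.*
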